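\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\seq{\subseteq}
\def\inv{^{-1}}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cT{\mathcal T}
\def\cZ{\mathcal Z}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\F{\mathbb F}
\def\Z{\mathbb Z}
\def\U{\mathrm U}
\def\VC{\operatorname{VC}}
\def\smd{\mathbin{\triangle}}

\title{Approximate subgroups with bounded higher-arity VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $k\geq 2$, we prove a structure theorem for finite subsets $A$ of arbitrary groups with small tripling and bounded $\VC_k$-dimension. Up to a small error, $A$ is a union of boundedly many translates of nil-Bohr subsets of a coset nilprogression. These subsets involve the finite part of the progression only through a nilpotent quotient of class $2k-2$. The number $2k-2$ is optimal, although the abelian theory suggests $k$. The corresponding theorem for $k=1$ is due to Conant and Pillay, and the case $k=2$ in $\F_p^n$ to Terry and Wolf. Our main tool is a higher-order stabilizer theorem for pseudofinite approximate groups. It also gives an inverse theorem for the Gowers norms on approximate subgroups of arbitrary groups.
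\end{abstract}

\maketitle

\section{Introduction}

\subsection{Small tripling in arbitrary groups}
A nonempty finite subset $A$ of a group $G$ has \textbf{$K$-tripling} if $|A^3|\leq K|A|$. Such sets were described by Breuillard, Green, and Tao \cite{BGT}, following work of Hrushovski \cite{Hru}. Write $A^{\pm n}=(A\cup A\inv\cup\{1\})^n$. By Tao's product set estimates \cite{TaoPSE}, we have $|A^{\pm n}|\leq O_{K,n}(|A|)$, and $A^{\pm2}$ is an $O_K(1)$-approximate group. Applying \cite[Theorem 2.10]{BGT} to it, and dividing the side lengths by the normal form constant, gives the following.

\begin{theorem}[Breuillard--Green--Tao]\label{thm:BGT}
Suppose $A\seq G$ has $K$-tripling. Then there are a finite subgroup $H$, elements $u_1,\ldots,u_r$ normalizing $H$ with $r\leq O_K(1)$, and integers $L_1,\ldots,L_r\geq0$ such that:
\begin{enumerate}[$(i)$]
\item $\langle H,u_1,\ldots,u_r\rangle/H$ is nilpotent of class $O_K(1)$;
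\item the products $u_1^{n_1}\cdots u_r^{n_r}h$, for $|n_i|\leq L_i$ and $h\in H$, are distinct and lie in $A^{\pm8}$;
\item there are at least $|A|/O_K(1)$ such products.
\end{enumerate}
\end{theorem}

The theorem places no restriction on the finite group $H$, and it does not say how $A$ sits inside the translates of the progression. Without further hypotheses nothing can be said, since any dense subset of any finite group has small tripling.

\subsection{VC-dimension}
One hypothesis that does determine the shape of $A$ is a bound on the VC-dimension of its family of left translates. This was studied for abelian groups by Alon, Fox, and Zhao \cite{AFZ} and by Sisask \cite{Sis}, and for finite groups by Conant, Pillay, and Terry \cite{CPT}. The general result is as follows, in a slightly weakened form.

\begin{theorem}[Conant--Pillay \cite{CP}]\label{thm:CP}
Suppose $A\seq G$ has $K$-tripling and VC-dimension less than $d$. For every $\epsilon>0$ there are a coset nilprogression $P$ of rank and step $O_{d,K,\epsilon}(1)$, and a set $D$ of size $O_{d,K,\epsilon}(1)$, such that $|A\smd DP|<\epsilon|A|$.
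\end{theorem}

Conant and Terry \cite{CT} have since obtained polynomial dependence on $K$ and $\epsilon$. Both proofs rest on a stabilizer theorem: $A$ is almost invariant under a set of translations of size comparable to $|A|$.

\subsection{Higher arity}
VC-dimension is the first level of a hierarchy coming from Shelah's $k$-dependent theories \cite{Sh,CPaT}.

\begin{definition}
A set $A\seq G$ has \textbf{$\VC_k$-dimension at least $d$} if there are $b_{i,j}\in G$, for $i\in[k]$ and $j\in[d]$, and $a_S\in G$, for $S\seq[d]^k$, such that
\[
a_Sb_{1,j_1}\cdots b_{k,j_k}\in A\iff(j_1,\ldots,j_k)\in S.
\]
\end{definition}

For $k\geq2$ the stabilizer theorem fails. A quadric of high rank in $\F_p^n$ has bounded $\VC_2$-dimension, but it is nearly independent of almost all of its translates. Terry and Wolf \cite{TW} showed that quadrics account for everything in that case: for odd $p$, a subset of $\F_p^n$ of bounded $\VC_2$-dimension is close to a union of atoms of a quadratic factor of bounded complexity. See \cite{ST} for quantitative refinements.

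For general $k$, Chernikov and Towsner \cite{ChT} proved that a $(k+1)$-ary relation of bounded $\VC_k$-dimension is close to a bounded Boolean combination of $k$-ary relations. In a finite abelian group this can be turned into algebraic structure by the inverse theory of the Gowers norms \cite{GTZ,Sz,CS,CGS}. That theory does not apply to an arbitrary group. The nonabelian theorem of Candela and Szegedy \cite{CS} concerns nilpotent objects. Its seminorms are defined by Host--Kra cubes, and differ from the norm that governs the relation $x_0\cdots x_k\in A$. For arbitrary finite groups, Gowers and Hatami \cite{GH} treat the $U^2$-norm. Jamneshan and Thom \cite{JTh} treat nearly extremal functions for higher norms on perfect groups of bounded commutator width.

In this paper we extend Theorem \ref{thm:CP} to every level of the hierarchy, in every group.

\section{Main results}

\subsection{Nil-Bohr sets in progressions}
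The structured sets are defined using compact nilspaces of finite rank, as in \cite{CS}. The basic examples of these are filtered nilmanifolds. There are countably many up to isomorphism. Fix an enumeration $X_1,X_2,\ldots$ and a Riemannian metric on each. A map from a finite group $N$ to a nilspace is a \emph{morphism} if it sends the Host--Kra cubes of the lower central series of $N$ to cubes (see Section \ref{sec:comb}).

\begin{definition}
Let $\phi\colon N\to X_i$ be a morphism, where $i\leq C$ and $X_i$ is $s$-step. A \textbf{nil-Bohr set} of degree $s$ and complexity $C$ is the preimage under such a $\phi$ of a ball of radius at least $1/C$. A \textbf{nilspace polynomial} of degree $s$ and complexity $C$ is a function $F\circ\phi$, bounded by $1$, where $F\colon X_i\to\C$ is $C$-Lipschitz.
\end{definition}

For subgroups $H\trianglelefteq\Gamma$, write $[H,_c\Gamma]=[H,\Gamma,\ldots,\Gamma]$ with $c$ copies of $\Gamma$.

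\begin{definition}\label{def:prog}
An \textbf{ordered coset nilprogression} $P$ of rank $r$ in $G$ is given by a finite subgroup $H$, elements $u_1,\ldots,u_r$ normalizing $H$, and positive integers $L_1,\ldots,L_r$, subject to two conditions. First, if $\Gamma=\langle H,u_1,\ldots,u_r\rangle$, then $\Gamma/H$ is nilpotent; its class is the \textbf{step} of $P$. Second, the map
\[
\iota\colon N(P):=\Z/L_1\Z\times\cdots\times\Z/L_r\Z\times H\to G,\qquad
\iota(n,h)=u_1^{n_1}\cdots u_r^{n_r}h,
\]
where $0\leq n_i<L_i$, is injective. We identify $P$ with the image of $\iota$.

A \textbf{nil-Bohr subset of $P$ of class $c$} is obtained by taking a nil-Bohr set in $N(P)/[H,_c\Gamma]$, pulling it back to $N(P)$, and applying $\iota$. \textbf{Nilspace polynomials on $P$ of class $c$} are defined in the same way.
\end{definition}

A nil-Bohr subset of class $c$ is thus a union of cosets of $M=[H,_c\Gamma]$. The group $H/M$ is nilpotent of class at most $c$, and $\Gamma/M$ is nilpotent of class at most $c$ plus the step of $P$.

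\begin{theorem}[main result]\label{thm:main}
Let $k\geq2$. Suppose $G$ is a group and $A\seq G$ has $K$-tripling and $\VC_k$-dimension less than $d$. Given $\epsilon>0$, there are $C\leq O_{d,k,K,\epsilon}(1)$ and an ordered coset nilprogression $P$, of rank and step $O_K(1)$, satisfying the following properties.
\begin{enumerate}[$(i)$]
\item $P\seq A^{\pm8}$ and $|P|\geq|A|/C$.
\item There are $n\leq C$, elements $g_1,\ldots,g_n\in G$, and nil-Bohr subsets $B_1,\ldots,B_n$ of $P$, of class $2k-2$, degree $k(k-1)$, and complexity $C$, such that
\[
|A\smd(g_1B_1\cup\cdots\cup g_nB_n)|<\epsilon|A|.
\]
\end{enumerate}
If $G$ has finite exponent, and $C$ is allowed to depend on it, then $P$ can be taken to be a subgroup.
\end{theorem}

In a finite group the progression can be replaced by a normal subgroup. Write $\gamma_i(H)$ for the lower central series, with $\gamma_0(H)=\gamma_1(H)=H$.

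\begin{theorem}\label{thm:finite}
Let $k\geq2$. Suppose $G$ is a finite group and $A\seq G$ has $\VC_k$-dimension less than $d$. Given $\epsilon>0$, there are $C\leq O_{d,k,\epsilon}(1)$ and a normal subgroup $H$ of index at most $C$ with the following property. Up to fewer than $\epsilon|G|$ elements, $A$ is a union of at most $C$ left translates of preimages of nil-Bohr sets in $H/\gamma_{2k-1}(H)$ of degree $k(k-1)$ and complexity $C$.
\end{theorem}

For $k=2$, the class and the degree are both $2$. So sets of bounded $\VC_2$-dimension are quadratic in every finite group. One might then expect class $k$ and degree $k$ in general. This is false for every $k\geq3$.

\begin{theorem}\label{thm:sharp}
For every $k\geq2$ there are finite groups $G_n$ of exponent $O_k(1)$, and sets $A_n\seq G_n$ of density $1/2$ and $\VC_k$-dimension $O_k(1)$, with the following property. If $H\leq G_n$ has index less than $2^{n/2}$, and $B$ is a union of left cosets of $\gamma_{2k-2}(H)$, then $|A_n\smd B|=|A_n|$.

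In particular, in Theorems \ref{thm:main} and \ref{thm:finite} the class $2k-2$ is optimal, and the degree cannot be made smaller than $2k-2$.
\end{theorem}

Our stabilizer theorem does not itself involve VC-dimension. It also yields the following inverse theorem.

\begin{theorem}\label{thm:inverse}
Let $k\geq2$ and $\delta>0$. Suppose $A\seq G$ has $K$-tripling, and $f\colon G\to\C$ is supported on $A$, is bounded by $1$, and satisfies
\[
\Big|\sum_{x,h_0,\ldots,h_k\in G}\ \prod_{\omega\in\{0,1\}^{k+1}}\mathcal C^{|\omega|}f(xh_0^{\omega_0}\cdots h_k^{\omega_k})\Big|\geq\delta|A|^{k+2},
\]
where $\mathcal C$ is complex conjugation. Then there are $C\leq O_{k,K,\delta}(1)$, an ordered coset nilprogression $P\seq A^{\pm8}$ of rank and step $O_K(1)$ with $|P|\geq|A|/C$, an element $g\in G$, and a nilspace polynomial $\psi$ on $P$ of class $2k-2$, degree $k(k-1)$, and complexity $C$, such that
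\[
\big|\E_{x\in P}f(gx)\overline{\psi(x)}\big|\geq1/C.
\]
\end{theorem}

\subsection{Sketch of the proofs}
As in \cite{Hru,BGT,CP}, we pass to an ultraproduct and work in a group $\Sigma$ with a $\sigma$-finite bi-invariant measure. Bounded $\VC_k$-dimension implies that $1_A$ has \emph{order $k$}, meaning that $1_A(x_0\cdots x_k)$ is measurable with respect to functions of at most $k$ of the variables. The main task is to show that a function of order $k$ is almost invariant under $[H',_{2k-2}\Gamma']$, for suitable finite-index subgroups $H'$ and $\Gamma'$ of the groups supplied by Theorem \ref{thm:BGT}.

Induction on $k$ does not work directly. A derivative in a direction $g$ has lower order, but the subgroups it requires depend on $g$. We therefore keep all directions of differentiation as parameters. We give weight $1$ to a parameter and weight $2$ to a group variable, so that a function of order $k$ has weight $2k$. We show that functions of weight $m$ are spanned by modules of finite rank over functions of weight $m-1$. The left and right translation cocycles of such a module have weight $m-1$, even when the translating element is counted as a new parameter.

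The key step (Lemma \ref{lem:commute}) compares these two cocycles. If a subgroup $M$ fixes both, then, after a harmless shrinking, $[M,\Sigma_1]$ fixes a basis of the module. Here $\Sigma_1$ is a subgroup of positive measure that does not depend on the parameters. Each unit of weight above $2$ thus costs one commutator, which explains the number $2k-2$.

Once nilpotence is known, a variant of the same induction passes from order $k$ to Host--Kra cubes. We then apply the regularity theorem of \cite{CS}.

\subsection{A note on bounds}
The constants $C$ are ineffective. For $k\geq3$ we determine the optimal class, but we only locate the optimal degree between $2k-2$ and $k(k-1)$. We keep the language of nilspaces throughout. For the passage from nilspaces to nilmanifolds, see the recent embedding theorem of Candela, Gonz\'alez-S\'anchez, and Szegedy \cite{CGS}, which is not used here.

\section{Combinatorial preliminaries}\label{sec:comb}

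Let $N$ be a finite group, and identify $\{0,1\}^n$ with the subsets of $[n]$. The \textbf{Host--Kra cube group} $C^n(N)\leq N^{\{0,1\}^n}$ is generated by the maps which, for some $S\seq[n]$ and $z\in\gamma_{|S|}(N)$, equal $z$ on $\{\omega:S\seq\omega\}$ and $1$ elsewhere.

List the subsets of $[n]$ in order of nondecreasing size, and take all products over subsets in this order. Each cube has a unique expression
\[
\textstyle q(\omega)=\prod_{S\seq\omega}z_S,\qquad z_S\in\gamma_{|S|}(N).
\]
Indeed, the generators belonging to any final segment of the list generate a normal subgroup, and the $z_S$ are recovered successively from the values $q(S)$. Note that the restriction of $q$ to the face $\omega_i=0$ carries the same information as $(z_S)_{i\notin S}$. For $f\colon N\to\C$, set
\[
\|f\|_{[n]}^{2^n}=\E_{q\in C^n(N)}\prod_\omega\mathcal C^{|\omega|}f(q(\omega)).
\]
This quantity is unchanged by pulling $f$ back along a surjective homomorphism.

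\begin{lemma}\label{lem:CS}
For each $i\in[n]$, let $b_i$ be a function of $(z_S)_{i\notin S}$ bounded by $1$. Then $\big|\E\, f(\prod_Sz_S)\,b_1\cdots b_n\big|\leq\|f\|_{[n]}$.
\end{lemma}
\begin{proof}
Let $f_j(q)$ be the product of $\mathcal C^{|\omega|}f(q(\omega))$ over those $\omega$ with $\omega_{j+1}=\cdots=\omega_n=1$. Let $I_j$ be the maximum of $|\E_qf_j(q)\prod_{i>j}b_i(q)|$, over functions $b_i$ bounded by $1$ and depending only on the face $\omega_i=0$. It suffices to prove $I_j^2\leq I_{j+1}$.

Split cubes along coordinate $j+1$. Both halves lie in $C^{n-1}(N)$, and $C^n(N)$ contains the diagonal. So $C^n(N)=\{(tq,q):q\in C^{n-1}(N),\ t\in J\}$ for some subgroup $J$. Apply Cauchy--Schwarz in the lower half to remove $b_{j+1}$. We obtain an average over pairs of cubes $(tq,q)$ and $(tq,q')$ with the same lower half, in which $(q',q)$ is uniform in $C^n(N)$ and independent of $t$. The factors involving $f$ give $f_{j+1}(q',q)$. For fixed $t$ and $i>j+1$, the product $b_i(tq,q)\overline{b_i(tq,q')}$ depends only on the face $\omega_i=0$ of $(q',q)$. So the average is at most $I_{j+1}$.
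\end{proof}

A finite nilpotent group with these cubes is a coset nilspace of finite rank. The following is therefore a special case of \cite[Theorem 1.5]{CS}.

\begin{theorem}[Candela--Szegedy]\label{thm:CS}
For $s\geq1$ and $\eta,\delta>0$ there is $C$ such that the following holds. Every function $f$ bounded by $1$ on a finite nilpotent group can be written as $\psi+f_e+f_r$, where $\psi$ is a nilspace polynomial of degree $s$ and complexity $C$, $\|f_e\|_1\leq\eta$, $|f_r|\leq1$, and each of $\|f_r\|_{[s+1]}$, $|\langle f_r,\psi\rangle|$, and $|\langle f_r,f_e\rangle|$ is at most $\delta$.
\end{theorem}

We also use two classical facts about $\U(n)$ with the operator norm. \emph{Jordan's theorem} says that a finite subgroup of $\U(n)$ has an abelian subgroup of index $O_n(1)$. \emph{Kazhdan's theorem} \cite{Kaz} says that for each $\eta>0$ there is $\delta>0$ such that any map $\sigma$ from a finite group to $\U(n)$ with $\sup_{g,h}\|\sigma(gh)-\sigma(g)\sigma(h)\|\leq\delta$ is uniformly within $\eta$ of a homomorphism.

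\section{Pseudofinite preliminaries}

\subsection{Locally pseudofinite groups}
All ultraproducts are taken along a fixed nonprincipal ultrafilter on $\mathbb N$. An ultraproduct of sets or maps is \emph{internal}, and an ultraproduct of finite sets is \emph{pseudofinite}. By \emph{saturation} we mean that a countable family of internal sets with the finite intersection property has nonempty intersection. Commutator subgroups of internal groups are always formed internally.

A \textbf{locally pseudofinite set} is the union of an increasing sequence of nonempty pseudofinite sets whose sizes have finite ratios. It carries a complete $\sigma$-finite Loeb measure, unique up to scale. Products carry their own Loeb measures, and we use Keisler's Fubini theorem \cite{Kei} without comment. On a pseudofinite set, a bounded measurable function is almost everywhere the standard part of an internal function.

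A \textbf{locally pseudofinite group} $Q$ is a subgroup of an internal group that is a locally pseudofinite set. Its measure is bi-invariant. By Fubini, a measurable function invariant under almost every left translation is constant. Hence countably many left translates of any non-null measurable set cover $Q$ up to a null set.

Call $Q_0\leq Q$ \textbf{open} if it is measurable and non-null. Then $Q_0$ contains a non-null internal set $S$. By Ruzsa's covering argument, any internal $B\seq Q$ is covered by finitely many left translates of $SS\inv$. So $B$ meets finitely many left cosets of $Q_0$, each in an internal set. In particular, a measurable subgroup is open if and only if it has countable index.

\subsection{Complexes}
Consider a finite product $\prod_{i\in I}\Omega_i$ of locally pseudofinite sets. A \textbf{box} is a product of non-null internal subsets, with normalized measure. A \textbf{complex} is a nonempty family $\cK$ of sets of variables that is closed under subsets. A function is \textbf{$\cK$-measurable} if it is measurable for the $\sigma$-algebra generated by the null sets and the internal conditions on $(x_i)_{i\in S}$, for $S\in\cK$.

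On a box, let $\E_\cK$ denote the corresponding conditional expectation. If $\cK$ contains all singletons, then boxes are $\cK$-measurable. In that case $\E_\cK$ is defined on the whole product, for functions that are square integrable on boxes. The next lemma is of a standard kind (compare \cite{TaoCorr,ElSz}).

\begin{lemma}\label{lem:complex}
\begin{enumerate}[$(a)$]
\item $\E_\cK\E_\cL=\E_{\cK\cap\cL}$. Hence, on a box, the $L^2$-distance to the $\bigcap_i\cK_i$-measurable functions is at most the sum of the distances to the $\cK_i$-measurable functions.
\item Let $\cK$ be a complex on variables $y$, let $x$ be further variables, and let $x*\cK$ consist of the sets whose $y$-part is in $\cK$. Then $(\E_{x*\cK}F)(x,\cdot)=\E_\cK(F(x,\cdot))$ for almost every $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may work on a box, with bounded functions.

$(a)$ Choose complexes $\cK\cap\cL=\cL_0\subset\cdots\subset\cL_n=\cL$, adding one set at a time. Suppose $\cL_{i+1}=\cL_i\cup\{S\}$, and let $\partial S\seq\cL_i$ be the complex of proper subsets of $S$. If $F$ depends only on the variables in $S$, then $\E_{\cK\cup\cL_i}F=\E_{\partial S}F$. This is because a $(\cK\cup\cL_i)$-measurable function becomes $\partial S$-measurable when the variables outside $S$ are fixed. It follows that $\E_{\cK\cup\cL_i}$ takes $\cL_{i+1}$-measurable functions to $\cL_i$-measurable ones. Now use $\E_\cK=\E_{\cK\cup\cL_0}\cdots\E_{\cK\cup\cL_{n-1}}$.

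$(b)$ Almost all slices of an $(x*\cK)$-measurable function are $\cK$-measurable. So we may suppose that $\E_{x*\cK}F=0$, and that $F$ is internal. For each $x$, choose internally sets $E_S(x)$, for $S\in\cK$, maximizing $|\E_yF(x,y)\prod_S1_{E_S(x)}(y_S)|$. The product of indicators, multiplied by any internal phase depending on $x$, is $(x*\cK)$-measurable. So the maximum is infinitesimal for almost every $x$, as required.
\end{proof}

\subsection{Order and weight}
Let $\Sigma$ be a locally pseudofinite group.

\begin{definition}
A function $f\in L^\infty(\Sigma)$ has \textbf{order $k$} if $f(x_0\cdots x_k)$ is measurable for the complex of proper subsets of $\{x_0,\ldots,x_k\}$.
\end{definition}

The following is a qualitative form of the theorem of Chernikov and Towsner \cite{ChT}. It is our only use of the $\VC_k$ hypothesis.

\begin{proposition}\label{prop:VC}
If $A$ is an internal subset of the ambient group of finite $\VC_k$-dimension, then $1_{A\cap\Sigma}$ has order $k$.
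\end{proposition}
\begin{proof}
Let $F=1_A(x_0\cdots x_k)$ on a box, and let $F'$ be its projection to the complex of proper subsets. If $F\neq F'$, then $E=\{\eta<F'<1-\eta\}$ is non-null for some $\eta>0$. Fix $d$, and choose the elements $a_S$ and $b_{i,j}$ at random from the sides of the box.

The probability that they witness $\VC_k$-dimension at least $d$ is the integral of a product of factors $F$ or $1-F$. There is one factor for each edge of a complete $(k+1)$-partite hypergraph. We may replace $F$ by $F'$ one edge at a time, since every other factor omits a variable of that edge. By $k+1$ applications of Jensen's inequality, all edges lie in $E$ with positive probability. So the integral is positive for every $d$, a contradiction.
\end{proof}

Let $\Lambda$ be another locally pseudofinite group, the group of parameters, and set $Q=\Lambda\times\Sigma$. For a function $F$ on $Q$, write $F_p=F(p,\cdot)$. Define
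\[
\pi=\pi_{a,b}\colon\Lambda^a\times\Sigma^b\to Q,\qquad\pi(\bar p,\bar x)=(p_1\cdots p_a,\ x_1\cdots x_b).
\]

\begin{definition}
Give each $p_i$ weight $1$ and each $x_j$ weight $2$. For $m\geq2$, let $\cK_m$ be the complex of sets of total weight at most $m$. Let $\cZ_m=\cZ_m(\Lambda,\Sigma)$ be the set of $F\in L^\infty(Q)$ such that $F\circ\pi_{a,b}$ is $\cK_m$-measurable for all $a,b\geq1$.
\end{definition}

Thus $\cZ_m$ is the algebra of bounded functions measurable for a $\sigma$-algebra on $Q$. It is invariant under left and right translations.

\begin{lemma}\label{lem:proj}
This $\sigma$-algebra is $\sigma$-finite. If $\E_m$ is the conditional expectation onto it, and $a>m$ and $2b>m$, then $\E_{\cK_m}(F\circ\pi_{a,b})=(\E_mF)\circ\pi_{a,b}$.
\end{lemma}
\begin{proof}
The substitutions $(x_j,x_{j+1})\mapsto(x_jt\inv,tx_{j+1})$, and the analogous ones for the $p_i$, preserve $F\circ\pi$ and commute with $\E_{\cK_m}$. In the coordinates given by partial products, they translate every coordinate except the two full products. So $\E_{\cK_m}(F\circ\pi)=F'\circ\pi$ for some $F'$.

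We claim that $F'\in\cZ_m$. Let $a'\geq a$ and $b'\geq b$, and divide the two lists of variables into $a$ and $b$ nonempty intervals, respectively. Then $F'\circ\pi_{a',b'}$ is measurable for the complex obtained by pulling back $\cK_m$. A minimal set of weight greater than $m$ has at most $a$ variables of the first kind and $b$ of the second, so some division separates all its members. By Lemma \ref{lem:complex}$(a)$, $F'\circ\pi_{a',b'}$ is $\cK_m$-measurable. To reduce the number of variables, fix the last ones at typical values and absorb them by a translation. This proves the claim.

The map $F\mapsto F'$ is positive and $\cZ_m$-linear. It preserves integrals of nonnegative functions, as one sees by integrating $F\circ\pi$ with all variables except $p_a$ and $x_b$ restricted to a box. The lemma follows.
\end{proof}

In particular, $f$ has order $k$ if and only if $f\in\cZ_{2k}(1,\Sigma)$. Moreover, by Lemma \ref{lem:complex}$(b)$, applying $\E_m$ to each member of a jointly measurable family of functions gives a family with a jointly measurable version. We always use such versions.

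\section{The higher-order stabilizer theorem}\label{sec:stab}

In this section and the next we fix the following data.
\begin{enumerate}[$(1)$]
\item An internal group $\Gamma$, internally generated by a pseudofinite normal subgroup $H$ and finitely many elements $u_1,\ldots,u_r$, with $\Gamma/H$ nilpotent of finite class.
\item A locally pseudofinite group $\Sigma\leq\Gamma$, and infinite nonstandard integers $L_1,\ldots,L_r$, such that the products $u_1^{n_1}\cdots u_r^{n_r}h$, for $|n_i|\leq L_i$ and $h\in H$, are distinct and lie in $\Sigma$.
\end{enumerate}
The case $r=0$, in which $\Gamma=\Sigma=H$, is that of a pseudofinite group. A subgroup $M\leq H$ \textbf{fixes} a function $f$ on $\Sigma$ if, for every $h\in M$, we have $f(xh)=f(x)$ for almost every $x$.

\begin{definition}
A \textbf{pair} consists of internal normal subgroups $H'\leq\Gamma'$ of $\Gamma$, where $H'$ is a finite-index subgroup of $H$ and $\Gamma'$ has finite index in $\Gamma$. A \textbf{chain} is a decreasing sequence $(H_j,\Gamma_j)_{j\geq1}$ of pairs. Given a chain, set
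\[
\textstyle M_c=\bigcap_j[H_j,_c\Gamma_j].
\]
\end{definition}

Countably many chains have a common refinement, obtained by diagonal intersection. Refining a chain shrinks the groups $M_c$.

Let $\Sigma_0\leq\Sigma$ be open. Then $H\cap\Sigma_0$ is internal and of finite index in $H$. All standard powers of the $u_i$ lie in one internal subset of $\Sigma$, so there is a standard $e\geq1$ with $u_i^e\in\Sigma_0$ for all $i$. Take the least such $e$, and let $\Gamma(\Sigma_0)$ be the group internally generated by $H\cap\Sigma_0$ and the $u_i^e$. In a finitely generated free nilpotent group, the $e$th powers of the generators generate a subgroup of finite index. So $\Gamma(\Sigma_0)$ has finite index in $\Gamma$. In particular:
\begin{equation}\label{eq:index}
\text{an internal subgroup of $\Gamma$ containing an open subgroup has finite index.}
\end{equation}

\subsection{Finite-dimensional representations}
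A homomorphism from a subgroup of $H$ to $\U(n)$ is \textbf{definable} if it is the restriction of the standard part of an internal map.

\begin{lemma}\label{lem:lift}
Let $R=\bigcap_jR_j$, where $(R_j)$ is a decreasing sequence of internal subgroups of $H$. Let $\sigma\colon R\to\U(n)$ be a definable homomorphism.
\begin{enumerate}[$(a)$]
\item For some $j$ there is an internal representation of $R_j$ whose standard part, restricted to $R$, is equivalent to $\sigma$.
\item Suppose $n=1$, each $R_j$ is normal in $\Gamma$, and $\sigma$ is invariant under conjugation by an open subgroup $\Sigma_0$. Then $\sigma$ is trivial on $R\cap[R_j,\Gamma(\Sigma_0)]$ for some $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
By saturation, an internal unitary lift of $\sigma$ is a $\delta$-homomorphism on some $R_j$, for any given standard $\delta>0$. Kazhdan's theorem gives an internal representation $\sigma'$ within $1/2$ of it. Two unitary representations at uniform distance less than $1$ are equivalent: averaging over the closure of their joint image gives an invertible intertwiner. This proves $(a)$.

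For $(b)$, let $S$ be the internal generating set of $\Gamma(\Sigma_0)$. By saturation, after increasing $j$, we have $|\sigma'(g\inv hg)/\sigma'(h)-1|<1/2$ for all $h\in R_j$ and $g\in S$. A character with all values this close to $1$ is trivial. So $\sigma'$ on $R_j$ is invariant under $S$, and hence under $\Gamma(\Sigma_0)$.
\end{proof}

A definable representation $\tau$ of an internal finite-index subgroup $H_0\leq H$ is \textbf{tame} if some open subgroup of $\Sigma$ normalizes $H_0$ and preserves the equivalence class of $\tau$. A finite direct sum of tame representations, on their common domain, is tame.

\begin{lemma}\label{lem:tame}
If $\tau$ is tame, there is a pair $(H',\Gamma')$ such that $H'\leq H_0$, the group $\tau(H')$ is a torus, and $[H',\Gamma']\leq\ker\tau$. Every smaller pair has the same properties.
\end{lemma}
\begin{proof}
The image under $\tau$ of an internal subgroup is closed, by saturation. By Lemma \ref{lem:lift}$(a)$ and Jordan's theorem, the identity component $T$ of $\tau(H_0)$ is a torus. The group $\tau\inv(T)$ is internal, has finite index in $H$, and is normalized by an open subgroup. By \eqref{eq:index}, the intersection $H'$ of its $\Gamma$-conjugates has finite index in $H$. Any internal finite-index subgroup of $H'$ maps onto $T$.

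On $H'$, the representation $\tau$ is a sum of characters. Each lifts to a unique internal character, and an open subgroup permutes this finite set of internal characters. By \eqref{eq:index}, some internal finite-index normal subgroup $\Gamma'$ fixes each of them. Replace $H'$ by $H'\cap\Gamma'$.
\end{proof}

Let $H$ act on $L^2(\Sigma)$ by right translation. The next lemma is the base of our induction.

\begin{lemma}\label{lem:base}
Let $F\in\cZ_2(\Lambda,\Sigma)$. There is a countable set $\cT$ of classes of tame irreducible representations of $H$, closed under conjugation by $\Sigma$, with the following property. For almost every $p$, and every internal $B=BH\seq\Sigma$, the function $1_BF_p$ lies in the closed sum of the $\cT$-isotypic subspaces of $L^2(\Sigma)$.

In particular, $\bigcap_{\tau\in\cT}\ker\tau$ fixes almost every $F_p$, and so does $M_1$ for some chain.
\end{lemma}
\begin{proof}
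First consider a convolution $b*c$ of bounded functions with internal supports in $\Sigma$. On the functions supported in a given internal set, $c'\mapsto b*c'$ is Hilbert--Schmidt, by Bessel's inequality. So the right translates of $b*c$ by any internal subset of $\Sigma$ form a precompact set. The closed span of all its right translates is therefore separable, and all $H$-orbits in it are precompact.

This span is then a countable sum of finite-dimensional irreducible representations of $H$. They are definable, since their matrix coefficients are standard parts of internal averages. Their classes are permuted by $\Sigma$. The stabilizer of a class has countable index, and it is measurable because it is detected by an inner product of characters. So these representations are tame.

On each box, $F(p,x_1x_2)$ is an $L^2$-limit of sums $\sum_ia_i(p)b_i(x_1)c_i(x_2)$. Put $x_2=x_1\inv x$ and average over $x_1$ in a fixed non-null internal set. This exhibits $F$, on each box, as an $L^2$-limit of sums of functions of the form $a(p)(b*c)(x)$. Only countably many convolutions occur, and multiplication by $1_B$ commutes with $H$. This proves the first statement. The last one follows from Lemma \ref{lem:tame}.
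\end{proof}

\subsection{Frames}
Fix $m\geq3$. Let $Q=\Lambda\times\Sigma$, $X=\cZ_m$, $Y=\cZ_{m-1}$, and $\E_Y=\E_{m-1}$. We show that $X$ is a compact extension of $Y$ in the sense of Furstenberg and Zimmer \cite{Fur,Zim}, on both sides at once. In the abelian theory, such decompositions go back to Host and Kra \cite{HK} and Szegedy \cite{Sz}.

\begin{lemma}\label{lem:compact}
If $0\neq F\in L^2(X)$, there is $v\in L^2(X)$ such that $\E_Y(F(q\,\cdot)\bar v)\neq0$ for a non-null set of $q\in Q$. The same holds for right translates.
\end{lemma}
\begin{proof}
The two sides are symmetric. Suppose the conclusion fails on the left. Then for every $v\in L^2(Q)$ we have $\E_Y(F(q\,\cdot)v)=0$ for almost every $q$. Take $a,b$ large, and let $y$ range over $\Lambda^a\times\Sigma^b$.

Let $w(y)$ be bounded and supported in a box. Its projection to the $\sigma$-algebra generated by $\pi$ and $\cK_{m-1}$ is a limit of sums of functions $(v\circ\pi)w'$, with $w'$ being $\cK_{m-1}$-measurable. By Lemma \ref{lem:proj}, it follows that
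\[
\E_{\cK_{m-1}}\big(F(q\pi(y))w(y)\big)=0\quad\text{for almost every }q.
\]
So, on each box, $F(q\pi(y))$ is orthogonal to all products of a function of $y$ and a $(q*\cK_{m-1})$-measurable function.

On the other hand, $F(q\pi(y))$ is $\cK_m$-measurable when the two coordinates of $q$ are counted as variables. A set of weight at most $m$ either avoids both of them or belongs to $q*\cK_{m-1}$. So $F(q\pi(y))$ is orthogonal to itself, and $F=0$.
\end{proof}

A \textbf{module} is a closed subspace of $L^2(X)$ that is invariant under multiplication by $Y$ and under left translation. A \textbf{frame} of a module $W$ is a column vector $\varphi=(\varphi_1,\ldots,\varphi_n)$ of functions in $X$ such that $\E_Y(\varphi\varphi^*)=I$ and $W=\sum_iL^2(Y)\varphi_i$. In this case
\[
\varphi(qy)=\lambda_q(y)\varphi(y),\qquad\text{where }\lambda_q=\E_Y(\varphi(q\,\cdot)\varphi^*)\text{ is $\U(n)$-valued.}
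\]

\begin{proposition}\label{prop:frames}
$L^2(X)$ is an orthogonal sum of modules, each of which has a frame and is invariant under right translation by an open subgroup of $Q$.
\end{proposition}
\begin{proof}
Define the \emph{rank} of a module $W$ as the supremum of those $n$ for which there are $v_1,\ldots,v_n\in W$, and a $Y$-measurable set $E$ of finite positive measure, with $\E_Y(v_i\bar v_j)=\delta_{ij}1_E$.

A module of finite rank $n$ has a frame. To see this, patch together translates of such a family over a countable partition of $Q$. We obtain $\varphi$ with $\E_Y(\varphi\varphi^*)=I$, and it spans $W$ by maximality of $n$. Each translate of $\varphi$ is another such basis, so $|\varphi|^2$ is left-invariant. Thus $|\varphi|^2=n$, and $\varphi$ is bounded.

Next we show that modules of finite rank span $L^2(X)$. Suppose $F\neq0$ is orthogonal to all of them. Define a positive operator $T$ on $L^2(X)$ by
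\[
\langle Tv,v\rangle=\int_Q\|\E_Y(F(q\,\cdot)\bar v)\|_2^2\,dq.
\]
By conditional Cauchy--Schwarz, $\|T\|\leq\|F\|_2^2$. The operator commutes with $Y$ and with left translations, and vanishes on every module of finite rank. It is nonzero by Lemma \ref{lem:compact}. For $v_1,\ldots,v_n$ and $E$ as above, the conditional Bessel inequality gives
\[
\sum_i\langle Tv_i,v_i\rangle\leq\int_Q\int_E|F(qy)|^2\,dy\,dq=\|F\|_2^2\int1_E.
\]
So the spectral subspace of $T$ for $[\eta,\infty)$ is a module of rank at most $\|F\|_2^2/\eta$. It is nonzero for small $\eta>0$, a contradiction.

A module of finite rank is a finite orthogonal sum of irreducible ones. By polar decomposition, two irreducible modules are orthogonal unless they are isomorphic, through a unitary commuting with $Y$ and with left translations. Suppose $t$ orthogonal modules of rank $n$ are isomorphic, and choose frames $\varphi^1,\ldots,\varphi^t$ with the same $\lambda_q$. The pointwise inner products $\langle\varphi^i(y),\varphi^j(y)\rangle_{\C^n}$ are left-invariant. So they equal their conditional expectations $n\delta_{ij}$, and $t\leq n$. Hence the isotypic components have finite rank, and $L^2(X)$ is their orthogonal sum.

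Right translations permute the isotypic components. Let $W$ be one of them, and apply the right-hand version of Lemma \ref{lem:compact} to a nonzero $F\in W$. The resulting $v$ has nonzero projection to only countably many components. For each component $W'$, the set of $q$ carrying $W$ to $W'$ is measurable, as it is given by $\E_Y(\varphi(\cdot\,q)\varphi'^*)\neq0$ for their frames. One of these sets is therefore non-null. It is a coset of the stabilizer of $W$.
\end{proof}

Fix such a module with frame $\varphi$. Identify $\Sigma$ with $1\times\Sigma$, and let $\Sigma_0$ be the group of $g\in\Sigma$ whose right translation preserves the module. It has countable index and meets internal sets in internal sets, so it is open. For $g\in\Sigma$, put $\rho_g=\E_Y(\varphi(\cdot\,g)\varphi^*)$. If $g\in\Sigma_0$, then $\rho_g$ is unitary and $\varphi(yg)=\rho_g(y)\varphi(y)$.

The following lemma is the reason for our choice of weights.

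\begin{lemma}\label{lem:drop}
As functions of $((g,p),x)$, the entries of $\lambda_g(p,x)$ and $\rho_g(p,x)$ belong to $\cZ_{m-1}(\Sigma\times\Lambda,\Sigma)$.
\end{lemma}
\begin{proof}
Write each of $g$, $p$, $x$ as a product of many variables. Say that a set of variables has type $(\alpha,\beta,\gamma)$ if it has that many variables of the three kinds. The function $\varphi(p,gx)\varphi(p,x)^*$ is measurable for the complex $2\alpha+\beta+2\gamma\leq m$. By Lemmas \ref{lem:complex}$(b)$ and \ref{lem:proj}, $\lambda_g(p,x)$ is its projection to the complex $\beta+2\gamma\leq m-1$. By Lemma \ref{lem:complex}$(a)$, it is measurable for the intersection of these complexes.

On that intersection $\alpha+\beta+2\gamma\leq m-1$: use the first inequality if $\alpha\geq1$, and the second if $\alpha=0$. Such a set involves at most $\alpha+\beta$ of the parameter variables $(g_i,p_i)$, as required. The proof for $\rho$ is the same.
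\end{proof}

\subsection{Comparing the two cocycles}

\begin{lemma}\label{lem:commute}
There are a homomorphism $\theta\colon\Sigma_0\to\U(n)$, whose restriction to $H\cap\Sigma_0$ is tame, and an open subgroup $\Sigma_1\leq\Sigma_0$, with the following property.

Suppose $M\leq H\cap\ker\theta$ is normalized by $\Sigma_0$, and fixes $\lambda_g(p,\cdot)$ and $\rho_g(p,\cdot)$ for almost every $(g,p)$. Then for almost every $p$ there are finitely many definable characters of $M$, each invariant under conjugation by $\Sigma_1$, whose common kernel fixes $\varphi_p$.
\end{lemma}
\begin{proof}
Coefficients with respect to a frame are unique. So for $q,q'\in Q$ and $g,g'\in\Sigma_0$ we have, almost everywhere,
\begin{gather*}
\lambda_{qq'}(y)=\lambda_q(q'y)\lambda_{q'}(y),\qquad\rho_{gg'}(y)=\rho_{g'}(yg)\rho_g(y),\\
\rho_g(qy)\lambda_q(y)=\lambda_q(yg)\rho_g(y).
\end{gather*}
For a typical $y_0\in Q$, define $U\colon Q\to\U(n)$ by $U(y)=\lambda_{yy_0\inv}(y_0)$. The first identity gives
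\begin{equation}\label{eq:left}
U(qy)=\lambda_q(y)U(y)
\end{equation}
for almost every $q$. The $q$ for which this holds form a subgroup, so it holds for all $q$. Hence $U\inv\varphi$ is left-invariant, and $\varphi=Uv$ for a constant vector $v$.

For $g\in\Sigma_0$, the third identity shows that $U(y)\inv\rho_g(y)\inv U(yg)$ is left-invariant. Call its constant value $\theta(g)$, so that
\begin{equation}\label{eq:right}
U(yg)=\rho_g(y)U(y)\theta(g).
\end{equation}
By the second identity, $\theta$ is a homomorphism, and it is measurable. For a non-null internal $B\seq\Sigma_0$ we have $\theta(h)=\E_{x\in B}\theta(x)\inv\theta(xh)$. So $\theta$ is definable on $H\cap\Sigma_0$, and hence tame there. Let $\Theta$ be the identity component of the closure of $\theta(\Sigma_0)$, and set $\Sigma_1=\theta\inv(\Theta)$. This group is measurable and has finite index in $\Sigma_0$, so it is open.

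Now let $M$ be as in the statement, and fix a typical $p$. For almost every $g$, the identities \eqref{eq:left} and \eqref{eq:right} hold on the slice at $p$, and $M$ fixes $\lambda_g(p,\cdot)$ and $\rho_g(p,\cdot)$. Let $h\in M$. By \eqref{eq:left}, the function $U_p(x)\inv U_p(xh)$ is invariant under almost every left translation. So
\[
U_p(xh)=U_p(x)\sigma(h)
\]
for a homomorphism $\sigma\colon M\to\U(n)$. Averaging over $x$ shows that $\sigma$ is definable. Its kernel fixes $U_p$, and hence $\varphi_p$.

For almost every $g\in\Sigma_0$ and every $h\in M$, \eqref{eq:right} gives
\[
U_p(xhg)=\rho_g(p,x)U_p(x)\sigma(h)\theta(g)=U_p(xg)\,\theta(g)\inv\sigma(h)\theta(g).
\]
The left side also equals $U_p(xg)\sigma(g\inv hg)$. Therefore
\begin{equation}\label{eq:conj}
\sigma(g\inv hg)=\theta(g)\inv\sigma(h)\theta(g)\qquad\text{for all }h\in M.
\end{equation}
The $g$ satisfying \eqref{eq:conj} form a subgroup, so every $g\in\Sigma_0$ does.

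Taking $g\in M$, we see that $\sigma(M)$ is abelian. So $\sigma$ is a sum of characters. The closure of $\theta(\Sigma_0)$ permutes the finitely many weight spaces of $\sigma$, and the connected group $\Theta$ preserves each of them. By \eqref{eq:conj}, the characters are $\Sigma_1$-invariant.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm:stab}
Let $m\geq3$ and $F\in\cZ_m(\Lambda,\Sigma)$. Then there is a chain such that $M_{m-2}$ fixes $F_p$ for almost every $p$. In particular, if $k\geq2$, then every function of order $k$ on $\Sigma$ is fixed by $M_{2k-2}$ for some chain.
\end{theorem}
\begin{proof}
We use induction on $m$, for all $\Lambda$ at once. By Proposition \ref{prop:frames}, $F$ is on every box an $L^2$-limit of finite sums $\sum a_i\varphi_i$, where $a_i\in Y$ and the $\varphi_i$ are entries of frames. The $a_i$ are handled by induction, or by Lemma \ref{lem:base} if $m=3$. Since countably many chains have a common refinement, it suffices to treat one frame $\varphi$. Let $\theta$, $\Sigma_0$, and $\Sigma_1$ be as above.

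\medskip
\noindent\emph{Case 1: $m\geq4$.} By Lemma \ref{lem:drop} and induction, there is a chain such that $M=M_{m-3}$ fixes almost every $\lambda_g(p,\cdot)$ and $\rho_g(p,\cdot)$. Using Lemma \ref{lem:tame}, refine it so that $M_1\leq\ker\theta$ and $\Gamma_1\leq\Gamma(\Sigma_1)$. Then Lemma \ref{lem:commute} applies to $M$. By Lemma \ref{lem:lift}$(b)$, with $R_j=[H_j,_{m-3}\Gamma_j]$, every definable $\Sigma_1$-invariant character of $M$ is trivial on $M_{m-2}$. So $M_{m-2}$ fixes almost every $\varphi_p$.

\medskip
\noindent\emph{Case 2: $m=3$.} The argument above would give only $M_2$. We save one commutator by using divisibility.

Let $\tau_1$ be the restriction of $\theta$ to $H\cap\Sigma_0$. Let $\tau_2,\tau_3,\ldots$ list the representations given by Lemma \ref{lem:base} for the entries of $\lambda$ and $\rho$. By Lemma \ref{lem:tame}, there is a chain with $H_1\leq\Sigma_1$ such that $\tau_1\oplus\cdots\oplus\tau_j$ maps $H_j$ onto a torus and is trivial on $[H_j,\Gamma_j]$. Recall that $M_0=\bigcap_jH_j$, and set
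\[
\textstyle M=M_0\cap\bigcap_i\ker\tau_i.
\]
Then $M_0/M$ is abelian, and it is divisible by saturation. Lemma \ref{lem:commute} applies to $M$. So almost every $\varphi_p$ is fixed by the abstract commutator group $[M,\Sigma_1]$.

Since $m=3$, the entries of almost every $\varphi_p$ have order $1$. By Lemma \ref{lem:base} with trivial parameter group, their restrictions to internal sets $B=BH$ lie in sums of isotypic subspaces of tame representations. So it suffices to find one chain that works for all of these. More precisely, let $\nu$ be any tame representation of $H$, and let $V$ be its space of $[M,\Sigma_1]$-fixed vectors. We show that $V$ is fixed by the group $M_1$ of a chain that does not depend on $\nu$.

Let $(H',\Gamma')$ be given by Lemma \ref{lem:tame} for $\nu$. A divisible group has no nontrivial finite quotient, so $M_0=M(H'\cap M_0)$. The group $M_0\leq\Sigma_1$ preserves $V$. In this action $M$ is central and $H'\cap M_0$ is abelian. So $V$ is a sum of definable characters of $M_0$.

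Let $\chi$ be one of them. It is $\Sigma_1$-invariant on $M$, and $\Gamma'$-invariant on $H'\cap M_0$. Hence it has finitely many $\Sigma_1$-conjugates $\chi_1,\ldots,\chi_t$, and they all agree on $M$. The definable character
\[
\xi=\chi^t/(\chi_1\cdots\chi_t)
\]
is trivial on $M$. By saturation, for some $j$ it is within $1/2$ of $1$, and hence trivial, on $M_0\cap\ker(\tau_1\oplus\cdots\oplus\tau_j)$. So $\xi$ is $\Gamma_j$-invariant, and $\chi^t$ is invariant under $\Gamma_j\cap\Sigma_1$. For $g$ in this group, the quotient of $\chi$ by its $g$-conjugate is a character of finite order of the divisible group $M_0/M$. It is therefore trivial.

Thus $\chi$ is invariant under the open subgroup $\Gamma_j\cap\Sigma_1$. By Lemma \ref{lem:lift}$(b)$, it is trivial on $M_0\cap[H_l,\Gamma(\Gamma_j\cap\Sigma_1)]$ for some $l$. So any refinement $(H'_j,\Gamma'_j)$ of our chain with $\Gamma'_j\leq\Gamma(\Gamma_j\cap\Sigma_1)$ for all $j$ has the required property.
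\end{proof}

By saturation, if $M_c$ fixes $f\in L^\infty(\Sigma)$ and $B\seq\Sigma$ is internal, then
\begin{equation}\label{eq:approx}
\sup_{h\in[H_j,_c\Gamma_j]}\|f(\cdot\,h)-f\|_{L^2(B)}\to0\qquad\text{as }j\to\infty.
\end{equation}

\section{Measurability along commutator subgroups}

To apply Theorem \ref{thm:CS}, we need to know how many variables can interact with a variable ranging over a commutator subgroup. Theorem \ref{thm:stab} is the case $a=0$ of the next lemma.

\begin{lemma}\label{lem:face}
Let $m\geq2$, $a\geq0$, $c=\max(1,m-2-a)$, and $F\in\cZ_m(\Lambda,\Sigma)$. There is a chain with the following property. Let $R_j$ be an internal subgroup of $[H_j,_c\Gamma_j]$, for all large $j$. Let $(p,x_1,\ldots,x_a,y)$ range over a fixed box, and $h$ over $R_j$. Then, as $j\to\infty$, the function
\[
F(p,x_1\cdots x_ayh)
\]
is within $o(1)$ in $L^2$ of a function measurable for the complex of sets that omit at least one of $x_1,\ldots,x_a,h$.
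\end{lemma}
\begin{proof}
If $a=0$, compare with $F(p,y)$, using Theorem \ref{thm:stab} or Lemma \ref{lem:base}, together with \eqref{eq:approx} and dominated convergence. If $m=2$ and $a\geq1$, then the function is measurable with respect to functions of $p$, of $x_1$, and of $x_2\cdots x_ayh$. So there is no error at all.

Suppose $m\geq3$ and $a\geq1$, and use induction on $m$. The conclusion is preserved by sums, by products of bounded functions, and by $L^2$-limits on boxes. For the last point, note that the law of $(p,x_1\cdots x_ayh)$ is at most a constant multiple of the measure on a box, independently of $j$. The conclusion holds on $\cZ_{m-1}$ by induction, so it suffices to treat a frame $\varphi$. With $z=x_2\cdots x_ayh$, we have
\[
\varphi(p,x_1z)=\lambda_{x_1}(p,z)\varphi(p,z).
\]
The second factor omits $x_1$. By Lemma \ref{lem:drop}, the first is covered by the case $(m-1,a-1)$ with parameter $(x_1,p)$, and that case has the same value of $c$.
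\end{proof}

Next we substitute arbitrary functions for the variables. We do this by randomizing the factors of a product, a device familiar from complexity theory \cite{Kil}.

\begin{lemma}\label{lem:sub}
Let $f\in L^\infty(\Sigma)$ have order $k$. Fix $\ell\geq1$ and non-null internal sets $B,D\seq\Sigma$. Let $g$ range over $D$, and let $z_1,z_2,\ldots$ be finitely many variables ranging over pseudofinite sets. Let $w=w_1\cdots w_\ell$, where each $w_i$ is an internal $B$-valued function of a single $z$-variable.
\begin{enumerate}[$(a)$]
\item $f(gw)$ is measurable for the complex of sets containing at most $k$ of the $z$-variables.
\item Fix $a\geq0$, and take a chain and groups $R_j$ as in Lemma \ref{lem:face} for $f$, with $m=2k$. For $h\in R_j$, the function $f(gwh)$ is within $o(1)$ of a function measurable for the complex of sets that omit $h$ or contain fewer than $a$ of the $z$-variables. The error is uniform in the $z$-variables and the $w_i$.
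\end{enumerate}
\end{lemma}
\begin{proof}
We prove $(b)$. First consider $f(x_0\cdots x_\ell yh)$, with the $x_i$ and $y$ in a box. Given a set $T$ of $a$ of the $x$-variables, divide $x_0,\ldots,x_\ell$ into $a$ intervals, each containing one member of $T$. (If $a=0$, absorb all the $x_i$ into $y$.) Apply Lemma \ref{lem:face} to the products over these intervals. It shows that our function is within $o(1)$ of one measurable for the sets omitting a member of $T\cup\{h\}$. By Lemma \ref{lem:complex}$(a)$, it is within $o(1)$ of one measurable for the sets that omit $h$ or contain fewer than $a$ of the $x$-variables.

Now choose $t_0,\ldots,t_\ell\in D$ at random, and substitute
\[
x_0=gt_0,\qquad x_i=t_{i-1}\inv w_it_i\quad(1\leq i\leq\ell),\qquad y=t_\ell\inv.
\]
Then $x_0\cdots x_\ell y=gw$. For each value of the $z$-variables, $(g,\bar t)\mapsto(\bar x,y)$ is an injection from $D^{\ell+2}$ into a box depending only on $B$, $D$, and $\ell$. So the substitution multiplies the $L^2$-error by at most a constant. Fix a typical $\bar t$ for which the squared error is at most its average. Each $x_i$ now involves at most one $z$-variable, which proves $(b)$.

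For $(a)$, make the same substitution in $f(x_0\cdots x_\ell y)$, which is measurable for the sets of at most $k$ variables.
\end{proof}

\section{Proof of the main results}

\subsection{Main result: pseudofinite version}
We keep the data fixed at the start of Section \ref{sec:stab}.

\begin{theorem}\label{thm:UP}
Let $k\geq2$. Fix finitely many functions of order $k$ on $\Sigma$ that are bounded by $1$, a non-null internal set $D\seq\Sigma$, and $\eta>0$. Then there are standard integers $e,C\geq1$, and an internal finite-index subgroup $H'\leq H$ normal in $\Gamma$, satisfying the following properties.
\begin{enumerate}[$(i)$]
\item The group $H'$, the elements $u_i^e$, and the lengths $\lfloor L_i/e\rfloor$ define an internal ordered coset nilprogression $P$, whose step exceeds the class of $\Gamma/H$ by at most $1$.
\item For each of the given functions $f$, there is an internal family $(\psi_g)_{g\in D}$ of nilspace polynomials on $P$, of class $2k-2$, degree $k(k-1)$, and complexity $C$, such that
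\[
\E_{g\in D}\E_{x\in P}|f(gx)-\psi_g(x)|<\eta.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Take a chain satisfying Theorem \ref{thm:stab}, and Lemma \ref{lem:face} for all $a<k$, for each given $f$. For each $j$, choose $e$ so that every $u_i^e$ lies in $\Gamma_j$ and centralizes the finite group $H/H_j$. Let $H'=H_j$ and $L_i'=\lfloor L_i/e\rfloor$, and let $\Gamma'\leq\Gamma_j$ be internally generated by $H'$ and the $u_i^e$. Then $(H\cap\Gamma')/H'$ is central in $\Gamma'/H'$, so $(i)$ holds. We show that $(ii)$ holds when $j$ is large.

Let $N=N(P)$ and $s=k(k-1)$. For $S\seq[s+1]$, let $z_S$ range over $\gamma_{|S|}(N)$, and put $z=\prod_Sz_S$. Note that $z$ is uniform in $N$, and that $\gamma_i(N)=\gamma_i(H_j)$ for $i\geq2$. On the variables $g$ and $z_S$, let $\cK$ be the complex of sets whose indices $S$ do not cover $[s+1]$.

\medskip
\noindent\emph{Claim:} As $j\to\infty$, $f(g\iota(z))$ is within $o(1)$ in $L^2$ of a $\cK$-measurable function.

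\noindent\emph{Proof:} Let $S_1,\ldots,S_t$ be distinct sets covering $[s+1]$, listed in our fixed order. By Lemma \ref{lem:complex}$(a)$, it suffices to approximate by a function measurable for the sets omitting one of $z_{S_1},\ldots,z_{S_t}$.

Write $z_S=(n_S,h_S)$, so that $n_S=0$ when $|S|\geq2$. Then
\[
\iota(z)=\prod_{i=1}^r\Big(u_i^{-e\kappa_iL'_i}\prod_{|S|\leq1}u_i^{en_{S,i}}\Big)\cdot\prod_Sh_S,\qquad\kappa_i=\Big\lfloor\sum_Sn_{S,i}/L'_i\Big\rfloor.
\]
The carries $\kappa_i$ take boundedly many values. They are almost everywhere determined by the standard parts of the numbers $n_{S,i}/L'_i$, so they are $\cK$-measurable. It therefore suffices to treat the displayed product with the $\kappa_i$ replaced by constants. This product has boundedly many factors, each depending on at most one variable and lying in an internal set independent of $j$.

If $t>k$, apply Lemma \ref{lem:sub}$(a)$. Suppose $t\leq k$. Since $t(2k-1-t)\leq k(k-1)=s$, the largest set $S_t$ has at least $2k-t\geq2$ elements. Let $h$ be the product of $z_{S_t}$ and all later variables. Then $h$ is independent of the earlier variables, and is uniform in
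\[
R_j=\gamma_{|S_t|}(H_j)\leq[H_j,_{2k-1-t}\Gamma_j].
\]
Apply Lemma \ref{lem:sub}$(b)$ with $a=t-1$, taking the earlier variables as the $z$-variables. A set that omits $h$, or contains fewer than $t-1$ of the earlier variables, omits one of $z_{S_1},\ldots,z_{S_t}$. This proves the claim.
\medskip

Replace $f$ by an internal lift on a sufficiently large internal set. Let $M=[H',_{2k-2}\Gamma']$, and put $f_g(z)=\E_{h\in M}f(g\iota(z)h)$. This is a function on the nilpotent group $N/M$. By \eqref{eq:approx}, it differs from $f(g\iota(z))$ by $o(1)$ in $L^2(D\times N)$.

Fix a small $\eta'>0$, and then a large $j$ for which this difference is less than $\eta'$. By the claim, we may also assume that $f_g(z)$ is within $\eta'$ in $L^2$ of a finite sum $\sum_l\alpha_lb_{l,1}\cdots b_{l,s+1}$. Here $\alpha_l\in\C$, and $b_{l,i}$ is an internal function of $g$ and $(z_S)_{i\notin S}$ bounded by $1$. Choose a standard $\delta>0$ with $(2+\sum_l|\alpha_l|)\delta<\eta'$.

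Apply Theorem \ref{thm:CS} internally on $N/M$, with parameters $s,\eta',\delta$, to write $f_g=\psi_g+f_{g,e}+f_{g,r}$ for each $g$. Then $\|f_{g,r}\|_2^2\leq|\langle f_{g,r},f_g\rangle|+2\delta$. By Lemma \ref{lem:CS},
\[
\E_g\|f_{g,r}\|_2^2\leq\eta'+\delta\sum_l|\alpha_l|+2\delta\leq2\eta'.
\]
So the average in $(ii)$ is at most $2\eta'+\sqrt{2\eta'}$, which is less than $\eta$ for small $\eta'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:mainproof}
Suppose the theorem fails for some $d,k,K,\epsilon$, where the bounds on rank and step are those of Theorem \ref{thm:BGT}, plus one. For each $i$, choose a set $A_i\seq G_i$ for which it fails with $C=i$. Let $A\seq G$ be the ultraproduct. By {\L}o\'s's theorem, it suffices to find internal objects satisfying the conclusion for $A$ with a standard $C$.

Take the ultraproduct of the objects in Theorem \ref{thm:BGT}, and discard those $u_i$ for which $L_i$ is finite. Let $P_0\seq A^{\pm8}$ be the set of the remaining products. Then $|A|/|P_0|$ is finite. If the groups $G_i$ have bounded exponent, then no $u_i$ remains, and this will give the last assertion of the theorem.

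Let $\Gamma$ be internally generated by $H$ and the remaining $u_i$. The group $\langle A\rangle=\bigcup_nA^{\pm n}$ is locally pseudofinite, and $\Sigma=\Gamma\cap\langle A\rangle$ is an open subgroup of it. So we are in the setting of Section \ref{sec:stab}. Moreover, $A$ is a finite union of left translates of internal sets of the form $A'=a\inv A\cap\Sigma$. By Proposition \ref{prop:VC}, each $1_{A'}$ has order $k$. It suffices to approximate each $A'$ to any prescribed accuracy, using a common $P$.

Fix a non-null internal set $D\seq\Sigma$ containing every $A'P_0\inv$. Apply Theorem \ref{thm:UP} to the functions $1_{A'}$, with $\eta$ to be chosen. The resulting $P$ is contained in $P_0$, and $|A|/|P|$ is finite.

Fix $A'$, and write $\psi_g=F_g\circ\phi_g$. Cover the relevant nilspace by finitely many balls of radius $1/(8C)$. Let $W_g\seq P$ be the union of the nil-Bohr subsets given by those balls at whose center $\operatorname{Re}F_g>1/2$. Then $\operatorname{Re}\psi_g\geq3/8$ on $W_g$, and $\operatorname{Re}\psi_g\leq5/8$ on $P\setminus W_g$. Hence
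\[
\E_{g\in D}|(A'\cap gP)\smd gW_g|\leq3\eta|P|.
\]

Let $t>0$ be standard, and choose $n=\lceil t|D|/|P|\rceil$ independent random elements $g_1,\ldots,g_n\in D$. The number $n$ is finite. A given point of $A'$ lies in $g_iP$ with probability $|P|/|D|$. So
\[
\textstyle\E\,|A'\smd\bigcup_ig_iW_{g_i}|\leq\exp(-t)|A'|+3\eta(t+1)|D|.
\]
Since $|D|/|A|$ is finite and was fixed in advance, we may choose $t$, and then $\eta$, to make this an arbitrarily small multiple of $|A|$. \qed

\subsection{Proof of Theorem \ref{thm:finite}}
Let $G$ be an ultraproduct of counterexamples, and take $r=0$ and $\Gamma=\Sigma=H=D=G$. Theorem \ref{thm:UP} gives an internal normal subgroup $P=H'$ of finite index, for which $[H',_{2k-2}H']=\gamma_{2k-1}(H')$. The last two paragraphs of the previous proof apply, with errors measured against $|G|$. \qed

\subsection{Proof of Theorem \ref{thm:inverse}}
Take an ultraproduct of counterexamples, and define $P_0$ and $\Sigma$ as in Section \ref{sec:mainproof}. Let $f'=\E_{2k}f$, computed in the group $\langle A\rangle$ with trivial parameter group. Then $f'$ has order $k$ and is bounded by $1$.

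Only terms with $x\in A$ and $h_i\in A\inv A$ contribute to the sum in the hypothesis. So, for some $x$, the function $f(xh_0\cdots h_k)$ has nonzero inner product on a box with a product of functions, each omitting some $h_i$. By Lemma \ref{lem:proj}, $f'\neq0$. Thus $\int f\overline{f'}=\|f'\|_2^2>0$. After a left translation of both functions, we may assume that $\int_\Sigma f\overline{f'}\neq0$.

Choose a non-null internal $D\seq\Sigma$ containing $(\Sigma\cap\operatorname{supp}f)P_0\inv$. Then
\[
\beta=\E_{g\in D}f(gx)\overline{f'(gx)}
\]
is nonzero and does not depend on $x\in P_0$. Apply Theorem \ref{thm:UP} to the restriction of $f'$ to $\Sigma$, with $\eta=|\beta|/2$. For some $g\in D$ we get $|\E_{x\in P}f(gx)\overline{\psi_g(x)}|>|\beta|/2$. By {\L}o\'s's theorem, this contradicts the choice of counterexamples. \qed

\section{The class $2k-2$ is optimal}

The construction below is modeled on an example of Eberhard and Shumyatsky \cite{ES}. They used products of bilinear forms to build groups of class $4$ in which a positive proportion of triple commutators vanish.

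\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thm:sharp}}}]
Let $c=2k-2$ and $V=\F_2^n$. Let $G_n$ be the group of upper unitriangular matrices, with rows and columns indexed by $0,\ldots,c$, whose $(i,j)$ entry lies in $V^{\otimes(j-i)}$. Entries are multiplied in the tensor algebra. This group has exponent at most $2c$. Define a linear map $T\colon V^{\otimes c}\to\F_2$ by
\[
T(v_1\otimes\cdots\otimes v_c)=\prod_{i=1}^{k-1}\langle v_{2i-1},v_{2i}\rangle,
\]
and let $A_n=\{x\in G_n:T(x_{0,c})=0\}$. This set has density $1/2$.

We first bound the $\VC_k$-dimension. The $(0,c)$ entry of $x_0\cdots x_k$ is the sum of the tensors
\[
(x_0)_{i_0,i_1}\otimes\cdots\otimes(x_k)_{i_k,i_{k+1}},\qquad0=i_0\leq i_1\leq\cdots\leq i_{k+1}=c.
\]
In each term, each of the $c$ tensor positions belongs to one of the variables. For each $i\leq k-1$, join the variables owning positions $2i-1$ and $2i$. The resulting graph has $k+1$ vertices and at most $k-1$ edges, so it is disconnected. The value of $T$ on this term is therefore a product of two $\F_2$-valued functions, each omitting a variable.

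Thus the relation $x_0\cdots x_k\in A_n$ is determined by $b=O_k(1)$ such functions. As $x_0$ varies, each of them has at most $2^{d^{k-1}}$ restrictions to a $k$-dimensional grid of side $d$. So at most $2^{bd^{k-1}}$ subsets of the grid are cut out, and the $\VC_k$-dimension is at most $b$.

Now let $H\leq G_n$ have index less than $2^{n/2}$. Taking the superdiagonal is a homomorphism from $G_n$ onto $V^c$. The image of $H$ meets the $i$th factor in a subspace $V_i$ of dimension greater than $n/2$. So we can choose $v_i\in V_i$ with $\langle v_{2i-1},v_{2i}\rangle=1$ for all $i\leq k-1$. Let $h_i\in H$ have superdiagonal equal to $v_i$ in place $i$ and zero elsewhere.

The commutator $z=[h_1,\ldots,h_c]\in\gamma_c(H)$ differs from the identity only in its $(0,c)$ entry, which is $v_1\otimes\cdots\otimes v_c$. Hence $z^2=1$ and $A_nz=G_n\setminus A_n$. If $Bz=B$, then $A_n\smd B$ contains exactly one point of each pair $\{x,xz\}$. This proves the first assertion.

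For the second, the sets $A_n$ have $2$-tripling. Since the exponent is bounded, an ordered coset nilprogression in $G_n$ of bounded rank and of size at least $|A_n|/C$ has bounded lengths $L_i$. So its finite subgroup $H$ has bounded index. Its nil-Bohr subsets of class less than $c$ are unions of left cosets of $\gamma_c(H)$.

The same is true of nil-Bohr subsets of degree less than $c$. Indeed, multiplying one vertex of a constant $c$-dimensional cube by an element of $\gamma_c(H)$ gives another cube. In a nilspace of step less than $c$, a vertex of a $c$-dimensional cube is determined by the others. So a morphism into such a nilspace is constant on left cosets of $\gamma_c(H)$.
\end{proof}

\end{document}
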